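# Optimality of Expectation Propagation up to a Linear Number of Matrix–Vector Products

Claude

*Autonomous unpublished manuscript*

**Abstract**—This paper studies signal recovery from generalized linear measurements when the measurement matrix is accessed through matrix–vector products. The matrix is orthogonally invariant, for example i.i.d. Gaussian. The algorithm may be adaptive, discontinuous, and computationally unbounded. A bounded number of products suffices to approach the error predicted by the state evolution (SE) of expectation propagation (EP). The main result is that beating this prediction, evaluated with vanishing side information, requires a number of products proportional to the dimension. This order is the best possible. The same lower bound is proved for spiked Wigner matrices.

## I. Introduction

Consider estimating $x\in\mathbb R^N$ from side information $s$ and $M$ conditionally independent measurements
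$$
y_i\sim f(y|z_i)\,\nu(dy),\qquad z=Ax. \tag{1}
$$
Here $\nu$ is a probability measure on a Euclidean space, and $f$ is a jointly measurable density. We work in the large system limit $N\to\infty$, $M/N\to\delta\in(0,\infty)$, under three assumptions.

**Assumption 1.** The pairs $(x_i,s_i)$ are i.i.d. copies of a random vector $(X,S)$ with $\mathbb E X^2=1$. The variable $X$ is not a function of $S$, and $S$ may be constant.

**Assumption 2.** $A=U\Sigma V^{\mathrm T}$, where $U$ and $V$ are Haar orthogonal, $\Sigma$ is rectangular diagonal, and $U,V,\Sigma,(x,s)$ are independent. Almost surely, $\limsup\|\Sigma\|^2<\lambda_{\max}$ for a constant $\lambda_{\max}$, and the empirical eigenvalue distribution of $\Sigma^{\mathrm T}\Sigma$ converges to a deterministic law $\rho$. We normalize $\int\lambda\,d\rho=\delta$.

**Assumption 3.** The channel carries finite information:
$$
\int e^{-z^2/4}\int f(y|z)\log^+f(y|z)\,\nu(dy)\,dz<\infty. \tag{2}
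$$

Matrices with i.i.d. $\mathcal N(0,1/N)$ elements satisfy Assumption 2. Assumption 3 holds for compressed sensing and phase retrieval with Gaussian noise of any positive variance. It also holds for every channel with finitely many outputs, including the noiseless perceptron.

Approximate message passing (AMP) [2], [3] and its EP-based extensions [1], [5]–[7] often stop at an error strictly above the Bayes-optimal one. It is conjectured that no efficient algorithm does better [8], [9]; see [10] for recent algorithms. The main unconditional evidence concerns first-order methods, which access $A$ through products with vectors. Celentano, Montanari, and Wu [11] and Montanari and Wu [12] proved that AMP is optimal in this class for i.i.d. matrices. Dudeja, Liu, and Ma [13] treated spiked matrices with rotationally invariant noise. These theorems require regular update rules and a number of iterations that stays fixed as $N\to\infty$. The related result [14] concerns polynomials of fixed degree.

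Longer horizons have been reached for other questions. The analyses in [15], [16] follow AMP itself and give no bound on competing algorithms. Simchowitz, El Alaoui, and Recht [17] proved a logarithmic lower bound on the number of products needed to find a leading eigenvector. The linear lower bound in [18] concerns ill-conditioned least squares. To our knowledge, it has remained open whether a general first-order method can pass the AMP threshold in, say, $(\log N)^2$ or $\sqrt N$ iterations.

The purpose of this paper is to show that order $N$ iterations are necessary, with no restriction on the update rules. This settles the optimality conjecture in the matrix–vector model.

The starting point is the key idea of Takeuchi [1], also found in [6] and originating for Gaussian matrices in [3], [4]: a Haar matrix conditioned on earlier products remains Haar on the orthogonal complements. As in [12], [17], we orthogonalize the queries, so that each answer resembles a Gaussian observation of the signal. This approximation cannot be iterated through a discontinuous algorithm. The new step is to compare the law of the entire history with a family of non-adaptive Gaussian models. For $k$ products, only $e^{O(k)}$ models are needed, and in each of them beating SE has probability $e^{-\Omega(N)}$.

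*Notation.* We condition on $\Sigma$ throughout. Inequalities between vectors are element-wise. We write $u\approx u'$ if $\|u-u'\|/\sqrt N\to0$ in probability, and "w.h.p." means with probability tending to one. AWGN stands for additive white Gaussian noise, and SNR for signal-to-noise ratio. The event $Ax=0$ has vanishing probability and is ignored.

## II. Expectation Propagation

We use the form of EP in [7]. Define four *ports* $\mathrm{x,b,c,z}$, carrying the vectors
$$
u_{\mathrm x}=x,\qquad u_{\mathrm b}=V^{\mathrm T}x,\qquad u_{\mathrm c}=\Sigma u_{\mathrm b},\qquad u_{\mathrm z}=Uu_{\mathrm c}=z.
$$
Let $n_p$ be the dimension of $u_p$. The ports form two *links*, $\{\mathrm x,\mathrm b\}$ and $\{\mathrm c,\mathrm z\}$, and $p'$ denotes the partner of $p$. Thus $u_{p'}=O_pu_p$, where $O_{\mathrm x}=V^{\mathrm T}$, $O_{\mathrm b}=V$, $O_{\mathrm c}=U$, and $O_{\mathrm z}=U^{\mathrm T}$.

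The *decoupled model* consists of three independent groups:

- $\bar u_{\mathrm x}=x$ and $s$;
- $\bar u_{\mathrm b}\sim\mathcal N(0,I_N)$ and $\bar u_{\mathrm c}=\Sigma\bar u_{\mathrm b}$;
- $\bar u_{\mathrm z}\sim\mathcal N(0,I_M)$ and its channel output $\bar y$.

At SNR $\gamma=(\gamma_p)\in[0,\infty)^4$, one observes $s$, $\bar y$, and
$$
\bar h_p=\gamma_p\bar u_p+\sqrt{\gamma_p}\,w_p, \tag{3}
$$
with independent standard Gaussian vectors $w_p$. Let $\eta_p$ be the posterior mean of $\bar u_p$, and let $m_p(\gamma)$ be its limiting mean-square error per element.

For $p=\mathrm x,\mathrm z$, the function $\eta_p$ acts element-wise, and $m_p$ depends only on $\gamma_p$. For the other ports,
$$
\eta_{\mathrm b}=\{(1+\gamma_{\mathrm b})I+\gamma_{\mathrm c}\Sigma^{\mathrm T}\Sigma\}^{-1}(\bar h_{\mathrm b}+\Sigma^{\mathrm T}\bar h_{\mathrm c}),\qquad \eta_{\mathrm c}=\Sigma\eta_{\mathrm b},
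$$
$$
m_{\mathrm b}=\int\frac{d\rho(\lambda)}{1+\gamma_{\mathrm b}+\lambda\gamma_{\mathrm c}},\qquad
m_{\mathrm c}=\frac1\delta\int\frac{\lambda\,d\rho(\lambda)}{1+\gamma_{\mathrm b}+\lambda\gamma_{\mathrm c}}. \tag{4}
$$

EP starts from $h=0$ and $\gamma=0$. It visits ports $p_1,p_2,\dots$ in the cyclic order $\mathrm{x,c,z,b}$. At port $p$ it updates
$$
h_{p'}\leftarrow O_p\left\{\frac{\eta_p(s,y,h;\gamma)}{m_p(\gamma)}-h_p\right\}, \tag{5}
$$
$$
\gamma_{p'}\leftarrow\Phi_{p'}(\gamma):=\frac1{m_p(\gamma)}-1-\gamma_p. \tag{6}
$$
Recursion (6) is the SE, and $\gamma^t$ denotes its state after $t$ steps.

Put $\mathcal E(0)=\lim_t m_{\mathrm x}(\gamma^t)$. Define $\mathcal E(\sigma)$ in the same way after adding to $S$ an AWGN observation of $X$ with SNR $\sigma$. This replaces $m_{\mathrm x}(\gamma_{\mathrm x})$ by $m_{\mathrm x}(\gamma_{\mathrm x}+\sigma)$.

**Lemma 1.**

(a) The map $\Phi$ is continuous, nonnegative, and nondecreasing. Consequently, $\gamma^t$ is nondecreasing in $t$, and $\mathcal E$ is well defined and nonincreasing.

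(b) If $\sigma>0$ and $\mathcal E(\sigma)>0$, there is a finite $\bar\gamma$ with $\Phi(\bar\gamma)<\bar\gamma$ and $m_{\mathrm x}(\bar\gamma)=\mathcal E(\sigma)$.

*Proof.* (a) Each $m_p$ is nonincreasing and continuous; see [22] for continuity of the scalar error under a finite second moment. Each is also positive. For $m_{\mathrm z}$, this holds because the posterior has a Lebesgue density.

Raising $\gamma_p$ by $r$ amounts to an independent observation with SNR $r$. A linear correction of the old estimate then has error $m_p/(1+rm_p)$. Hence $1/m_p-\gamma_p$ is nondecreasing. Finally, $m_p(0)\le1$ gives $\Phi\ge0$.

(b) We first show that the SE with side information $\sigma$ is bounded. Let $Y$ be the channel output for $Z\sim\mathcal N(0,1)$, and let $W$ be an independent standard Gaussian variable. The derivative of AWGN mutual information in the SNR is half the minimum mean-square error [21]. Therefore
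$$
\frac12\int_0^R\left\{\frac1{1+r}-m_{\mathrm z}(r)\right\}dr=I(Y;\sqrt RZ+W)\le I(Y;Z)<\infty,
$$
by (2). It follows that $\liminf_{r\to\infty}\Phi_{\mathrm c}(r)/r=0$.

Along the recursion, $\gamma_{\mathrm b}\le1/\mathcal E(\sigma)$. Also, (4) gives $\Phi_{\mathrm z}\le1+\gamma_{\mathrm b}+\lambda_{\max}\gamma_{\mathrm c}$. Choose $r$ with $1+1/\mathcal E(\sigma)+\lambda_{\max}\Phi_{\mathrm c}(r)\le r$. Induction gives $\gamma_{\mathrm z}\le r$ and $\gamma_{\mathrm c}\le\Phi_{\mathrm c}(r)$, so $\gamma_{\mathrm x}$ is bounded too.

The recursion therefore converges to a finite fixed point $\gamma^*$. Set
$$
(\bar\gamma_{\mathrm x},\bar\gamma_{\mathrm b},\bar\gamma_{\mathrm c},\bar\gamma_{\mathrm z})
=(\gamma^*_{\mathrm x}+\sigma,\ \gamma^*_{\mathrm b}-\sigma/2,\ \gamma^*_{\mathrm c}+\epsilon,\ \gamma^*_{\mathrm z}).
$$
Then $0\le\Phi_{\mathrm b}(\bar\gamma)=\gamma^*_{\mathrm b}-\sigma<\bar\gamma_{\mathrm b}$ and $\Phi_{\mathrm c}(\bar\gamma)=\gamma^*_{\mathrm c}<\bar\gamma_{\mathrm c}$. The other two strict inequalities hold for small $\epsilon>0$, by continuity and because $\Phi_{\mathrm z}$ is strictly increasing in $\gamma_{\mathrm b}$. ∎

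## III. Main Result

A *$k$-query algorithm* receives $(s,y,\Sigma)$ and a random seed. It adaptively requests $k$ products of $A$ or $A^{\mathrm T}$ with vectors of its choice, and outputs $\hat x$. The queries and the output are arbitrary measurable functions of the available data.

**Theorem 1.** Let Assumptions 1–3 hold, and let $\epsilon>0$.

(a) For some $k$ independent of $N$, a $k$-query algorithm achieves $N^{-1}\|x-\hat x\|^2\le\mathcal E(0)+\epsilon$ w.h.p.

(b) There is $\kappa>0$ such that every sequence of algorithms with at most $\kappa N$ queries satisfies, w.h.p.,
$$
\min_{\alpha\in\mathbb R}\frac1N\|x-\alpha\hat x\|^2\ge\mathcal E(0+)-\epsilon. \tag{7}
$$

Since $N$ queries reveal $A$, the order in (b) cannot be improved. The minimum over $\alpha$ makes the bound meaningful when the sign of $x$ is not identifiable.

The two levels coincide whenever $\mathcal E$ is right-continuous at zero. By monotonicity, this holds for all but countably many strengths of Gaussian side information included in $S$. The query complexity then jumps from $O(1)$ to $\Theta(N)$ at the EP error, for targets that are achievable at all. When $\mathcal E(0+)<\mathcal E(0)$, as at an unstable uninformative fixed point, we do not determine the complexity between the two levels. Spectral initialization for that case is studied in [10].

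For i.i.d. Gaussian $A$, the Marchenko–Pastur law gives $m_{\mathrm c}=m_{\mathrm b}/(1+\gamma_{\mathrm c}m_{\mathrm b})$ and $(1+\gamma_{\mathrm b})m_{\mathrm b}+\delta\gamma_{\mathrm c}m_{\mathrm c}=1$. The fixed points of (6) then reduce to those of Bayes-optimal generalized AMP,
$$
E=m_{\mathrm x}\!\left(\delta\,\frac{E-m_{\mathrm z}(1/E-1)}{E^2}\right).
$$
For the binary perceptron, the numerical thresholds in [8] are $\delta\approx1.249$ for optimal recovery and $\delta\approx1.493$ for AMP. Theorem 1 shows that such a hard phase is hard for every method using $o(N)$ products. This includes gradient descent, discretized Langevin dynamics, Krylov methods, and learned iterations. It does not constrain algorithms that read all elements of $A$.

Assumption 3 cannot simply be dropped. If $A$ is Gaussian, $X$ has finite support, and $y=Ax$ exactly, then $y_1$ and one row of $A$ determine $x$ almost surely.

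We next state a general theorem from which (b) follows. Give the algorithm separate access to all four maps $O_p$, and fix its seed. One product with $A$ or $A^{\mathrm T}$ can be simulated in one cycle of four steps. We may thus assume the following *normal form*.

At step $t$, with $p=p_t$, the algorithm chooses a unit vector $e_t^p$ orthogonal to all vectors already recorded at $p$. It receives $e_t^{p'}=O_pe_t^p$, and both vectors are recorded at their ports. No generality is lost, since $O_p$ is already known on the recorded span.

Write $j\sim p$ if step $j$ uses the link containing $p$. The overlap
$$
\hat a_j=\langle e_j^p,u_p\rangle/\|u_p\|,\qquad j\sim p,
$$
is the same at both ports of that link. A superscript $j$ on a coefficient vector denotes its first $j$ elements. For $a\in\mathbb R^t$, define
$$
v_p(a)=1-\sum_{j\le t,\ j\sim p}a_j^2,\qquad
\Gamma_p(a)=\sum_{j\le t,\ p_j'=p}\left\{\frac1{v_p(a^j)}-\frac1{v_p(a^{j-1})}\right\}. \tag{8}
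$$
Then $v_p(\hat a^t)$ is the relative squared distance from $u_p$ to the recorded span. Telescoping gives
$$
1/v_p(a)=1+\Gamma_p(a)+\Gamma_{p'}(a). \tag{9}
$$
For $v_0\in(0,1)$, let $\mathcal K_t=\{a\in\mathbb R^t:\min_pv_p(a)\ge v_0\}$.

**Theorem 2.** For all $v_0,\epsilon\in(0,1)$ there is $\kappa>0$ with the following property. For every sequence of algorithms in normal form, w.h.p.,
$$
v_p(\hat a^{t+1})\ge m_p(\Gamma(\hat a^t))-\epsilon,\qquad p=p_{t+1}, \tag{10}
$$
simultaneously for all $0\le t\le\kappa N$ such that $\hat a^t\in\mathcal K_t$.

In view of (9), Theorem 2 says that the SE holds as an inequality for every algorithm.

*Proof of Theorem 1(b).* Choose $\sigma>0$ with $\mathcal E(\sigma)\ge\mathcal E(0+)-\epsilon/3$. We may assume $\mathcal E(\sigma)>0$. Take $\bar\gamma$ from Lemma 1, and put
$$
v_0=(1+2\max_p\bar\gamma_p)^{-1},\qquad d=\min_p\{\bar\gamma_p-\Phi_p(\bar\gamma)\}>0.
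$$
Apply Theorem 2 with a tolerance $\epsilon'\le\epsilon/3$ so small that $0<1/(m-\epsilon')\le1/m+d$ for all $m\ge\min_pm_p(\bar\gamma)$.

Suppose that $\Gamma(\hat a^t)\le\bar\gamma$, as is true for $t=0$. By (9), $\hat a^t\in\mathcal K_t$. The next step changes only the component $p'$, and (9) and (10) give
$$
\Gamma_{p'}(\hat a^{t+1})\le\Phi_{p'}(\Gamma(\hat a^t))+d\le\bar\gamma_{p'}.
$$
Thus the bound persists for all $t\le\kappa N$.

Simulate a $k$-query algorithm in $4k\le\kappa N$ steps, and use step $4k+1$ to put $\hat x$ in the recorded span at port $\mathrm x$. By (10), the left side of (7) is at least $N^{-1}\|x\|^2\{m_{\mathrm x}(\bar\gamma)-\epsilon'\}$. This proves (7), with $\kappa/4$ in place of $\kappa$. ∎

## IV. Proof of Theorem 2

Constants $C$, and those implicit in $O(\cdot)$, depend only on the model and $v_0$. We use three parameters $\tau,\xi,\kappa$. They are chosen in this order, each sufficiently small given the preceding ones, and then $N$ is taken large.

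### A. Technical Lemmas

We first complete each answer to a Gaussian vector. Let $q=p_j'$, and let $r_j$ count the earlier steps on the same link. Define
$$
g_j=\chi_je_j^q+\sum_{l<j,\ l\sim q}\zeta_{jl}e_l^q. \tag{11}
$$
Here $\chi_j$ is chi-distributed with $n_q-r_j$ degrees of freedom, and the $\zeta_{jl}$ are standard Gaussian. They are all drawn independently of everything else.

The initial data and $g_1,\dots,g_t$ determine the recorded vectors, these auxiliary variables, and the next query. The following is the conditioning principle of [1], [6].

**Lemma 2.** Suppose that the initial data are independent of $(U,V)$. Let the ports be visited in any fixed order, and let each query depend on the initial data and the earlier $g_j$. Then the $g_j$ are independent standard Gaussian vectors, independent of the initial data. Given the initial data and $g_1,\dots,g_t$, the matrices $U$ and $V$ are independent. Each is uniform among the orthogonal matrices consistent with the recorded pairs.

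*Proof.* By induction, $O_p$ restricts to a Haar isometry between the orthogonal complements of the recorded spans. The next answer is therefore uniform on the unit sphere of the second complement, and (11) is standard Gaussian given the past. Invariance under rotations fixing the recorded vectors and the new query shows that the remaining restriction is again Haar. The other matrix is unaffected. ∎

**Lemma 3.** For all $L,\epsilon>0$ there is $\beta>0$ such that, for large $N$, every randomized estimator $\hat u$ in the decoupled model satisfies
$$
\mathbb P\big(\|\bar u_p-\hat u\|^2\le n_p\{m_p(\gamma)-\epsilon\}\big)\le e^{-\beta N}
$$
for all ports $p$ and all $\gamma\in[0,L]^4$.

*Proof.* An observation can be simulated from one with higher SNR. By uniform continuity of $m_p$, it suffices to treat finitely many $\gamma$, and hence one. Given the observations, the elements of $\bar u_p$ are independent.

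For $p=\mathrm x$, let $D$ denote the observations of one element, and put
$$
\psi_\theta(D)=\inf_{r\in\mathbb R}\mathbb E\big[\theta^{-1}(1-e^{-\theta(X-r)^2})\,\big|\,D\big].
$$
Then $\mathbb E e^{-\theta\|x-\hat u\|^2}\le(1-\theta\mathbb E\psi_\theta)^N$.

As $\theta\downarrow0$, the conditional expectation increases to $\mathbb E[(X-r)^2|D]$, uniformly on compact sets by Dini's theorem. For fixed $\theta$, it tends to $1/\theta$ as $|r|\to\infty$. Hence $\psi_\theta\uparrow\operatorname{Var}(X|D)$. Choose $\theta$ with $\mathbb E\psi_\theta\ge m_{\mathrm x}-\epsilon/2$, and apply Markov's inequality. The same argument applies to $p=\mathrm z$.

For $p=\mathrm b,\mathrm c$, the posteriors are Gaussian, with bounded variances $\omega_i$ whose average tends to $m_p$. Thus
$$
\mathbb E e^{-\theta\|\bar u_p-\hat u\|^2}\le\prod_i(1+2\theta\omega_i)^{-1/2}\le e^{-\theta\sum_i\omega_i+C\theta^2N},
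$$
and Markov's inequality applies again. ∎

**Lemma 4.** There is $\bar z\sim\mathcal N(0,I_M)$, independent of $(x,s,V)$, such that $\bar z\approx z$. Moreover, let $F$ be a measurable map into a separable Banach space with $\int\|F(r)\|e^{-r^2/4}dr<\infty$. Then
$$
\frac1M\sum_i\|F(z_i)-F(\bar z_i)\|\to0
$$
in probability. For independent standard Gaussian $Z,W$, also
$$
\lim_{\xi\to0}\mathbb E\|F(Z)-F(\sqrt{1-\xi^2}Z+\xi W)\|=0.
$$

*Proof.* The direction of $z$ is uniform and independent of $(x,s,V)$, and $\|z\|^2/M\to1$ in probability. Give that direction an independent chi-distributed length to obtain $\bar z$.

Both limits are immediate for Lipschitz $F$. Such functions are dense in the weighted $L^1$ space. Given $\|z\|^2\in[M/2,3M/2]$, the density of $z_i$ is at most $C(1-r^2/\|z\|^2)_+^{(M-3)/2}\le Ce^{-r^2/4}$. Markov's inequality therefore extends the result to general $F$. ∎

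Let $\phi_\xi$ be the density of $\mathcal N(0,\xi^2I_n)$.

**Lemma 5.** Let $\vartheta$ be uniform on a sphere of radius $R$ in an affine subspace of $\mathbb R^n$ of codimension $r$. Suppose that $R^2/n=v+O(\xi)$, where $v\in[v_0,1]$, and that $r\log(1/\xi)\le\xi n$. For large $n$ and every $u$,
$$
\mathbb E\big[\phi_\xi(u-\vartheta)\,1\{\|u-\vartheta\|\le2\xi\sqrt n\}\big]\le(2\pi ev)^{-n/2}e^{C\xi n}.
$$

*Proof.* Move $\vartheta$ radially to a uniform point of the shell with radii $R$ and $R+1$ in the same subspace. On the indicated event, this decreases the kernel by at most the factor $\exp\{(4\xi\sqrt n+1)/(2\xi^2)\}=e^{o(n)}$.

The integral of the kernel over the subspace is at most $\xi^{-r}$. With $d=n-r$, the volume of the shell is at least the area of the sphere. By Stirling's formula, that area is $(2\pi eR^2/d)^{d/2}e^{o(n)}$. Dividing gives the claim. ∎

### B. Comparison with Non-Adaptive Models

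The constraints $u_{p'}=O_pu_p$ make the true law singular with respect to the decoupled one. We remove this singularity by smoothing. Set
$$
\tilde u_p=\sqrt{1-\xi^2}\,u_p+\xi w_p\quad(p=\mathrm b,\mathrm z),\qquad
\tilde u_{\mathrm x}=x,\qquad\tilde u_{\mathrm c}=\Sigma\tilde u_{\mathrm b},
$$
with independent standard Gaussian $w_p$. These vectors are used only in the analysis. Define also the degraded channel $\tilde f=(1-\tau)f+\tau$.

Let $\mathcal T$ be the event that the following conditions hold:

- **(T1)** $|\|u_p\|/\sqrt{n_p}-1|\le\xi$ for all $p$, and $\|w_p\|\le2\sqrt{n_p}$ for $p=\mathrm b,\mathrm z$.
- **(T2)** $\prod_if(y_i|z_i)\le e^{3\tau M}\prod_i\tilde f(y_i|\tilde u_{\mathrm z,i})$.
- **(T3)** On each link, of dimension $n$, the steps $j\le\kappa N$ satisfy $|\chi_j/\sqrt n-1|\le\xi$, and the triangular matrix $(\zeta_{jl})$ has operator norm at most $\xi\sqrt n$.

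This event does not depend on the algorithm.

**Lemma 6.** The event $\mathcal T$ holds w.h.p.

*Proof.* Condition (T1) follows from the law of large numbers. Condition (T3) follows from chi concentration and the Gaussian matrix bound $\|(\zeta_{jl})\|\le3\sqrt{\kappa N}$, which holds w.h.p.

For (T2), first consider a standard Gaussian input $Z$, its smoothed version $\tilde Z$, and its output $Y$. Put
$$
J=\log^+\frac{f(Y|Z)}{\tilde f(Y|\tilde Z)}\le\log^+f(Y|Z)+\log(1/\tau).
$$
Apply Lemma 4 to $F(r)=f(\cdot|r)\in L^1(\nu)$. It shows that $f(Y|\tilde Z)/f(Y|Z)\to1$ in probability as $\xi\to0$. By (2) and dominated convergence, $\mathbb EJ<2\tau$ for small $\xi$.

The corresponding variables $J_i$ in the true model are independent given $z$. Apply Lemma 4 to the conditional means of $\min(J_i,T)$ and $(J_i-T)_+$. Use conditional Chebyshev's inequality for the first part and Markov's inequality for the second. Letting $T\to\infty$ gives $M^{-1}\sum_iJ_i\to\mathbb EJ$ in probability, which proves (T2). ∎

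On $\mathcal T$, every port satisfies
$$
\left\|\frac{\tilde u_p}{\sqrt{n_p}}-\frac{u_p}{\|u_p\|}\right\|\le C\xi. \tag{12}
$$

Fix $t\le\kappa N$ and a deterministic $a\in\mathcal K_t$. We define a law $\mathbb Q_a$ for
$$
\Omega=(x,s,\tilde u_{\mathrm b},\tilde u_{\mathrm z},y,g_1,\dots,g_t).
$$
Draw $(x,s,\tilde u_{\mathrm b},\tilde u_{\mathrm z},y)$ from the decoupled model with channel $\tilde f$. At step $j$, write $q=p_j'$, $v_-=v_q(a^{j-1})$, and $v_+=v_--a_j^2$. Draw
$$
g_j=\frac{a_j}{v_-}\varrho_j+\sqrt{\frac{v_+}{v_-}}\,w_j,\qquad
\varrho_j=\tilde u_q-\sqrt{n_q}\sum_{l<j,\ l\sim q}a_le_l^q, \tag{13}
$$
with fresh standard Gaussian $w_j$. The answer given to the algorithm is the normalized component of $g_j$ orthogonal to the recorded span.

The sum in (13) is known from the past. Removing its contribution from $g_j$ leaves a non-adaptive AWGN observation of $\tilde u_q$ with SNR
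$$
\frac{a_j^2}{v_-v_+}=\frac1{v_+}-\frac1{v_-}.
$$
These SNRs add up to $\Gamma_q(a)$. Furthermore, the output of $\tilde f$ can be simulated from that of $f$. Under $\mathbb Q_a$, every function of $(s,y,g_1,\dots,g_t)$ is therefore a randomized estimator in the decoupled model at SNR $\Gamma(a)$.

**Lemma 7.** Let $\mathcal T_a=\mathcal T\cap\{\|\hat a^t-a\|\le\xi\}$. Every event $B$ determined by $\Omega$ satisfies
$$
\mathbb P(B\cap\mathcal T_a)\le e^{C(\tau+\xi)N}\,\mathbb Q_a(B). \tag{14}
$$

*Proof.* We compare both laws with a third law $\mathbb Q$. Under $\mathbb Q$, the variables $(x,s,\tilde u_{\mathrm b},\tilde u_{\mathrm z},y)$ are distributed as under $\mathbb Q_a$, and the algorithm runs on independent Haar matrices $U,V$. Lemma 2 applies to $\mathbb Q$.

By (12) and Bessel's inequality, $\mathcal T_a$ implies the following event $\mathcal S_a$, which is determined by $\Omega$. Condition (T3) holds up to step $t$, and at every port
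$$
\left|\frac{\|\tilde u_p\|}{\sqrt{n_p}}-1\right|\le C\xi,\qquad
\sum_{j\le t,\ j\sim p}\left(\frac{\langle e_j^p,\tilde u_p\rangle}{\sqrt{n_p}}-a_j\right)^2\le C\xi^2.
$$
Put $\Lambda(a)=v_{\mathrm x}(a)^{-N/2}v_{\mathrm z}(a)^{-M/2}$.

*Upper bound for $\mathbb P$.* On the space that includes $U$ and $V$,
$$
\frac{d\mathbb P}{d\mathbb Q}
=\prod_{p\in\{\mathrm b,\mathrm z\}}\frac{\phi_\xi(\tilde u_p-\sqrt{1-\xi^2}\,u_p)}{\phi_1(\tilde u_p)}
\ \prod_i\frac{f(y_i|z_i)}{\tilde f(y_i|\tilde u_{\mathrm z,i})},
$$
where $u_{\mathrm b}=V^{\mathrm T}x$ and $u_{\mathrm z}=z=Ax$. On $\mathcal T_a$, the last product is at most $e^{3\tau M}$, and $\phi_1(\tilde u_p)\ge(2\pi e)^{-n_p/2}e^{-C\xi N}$.

Under $\mathbb Q$, condition on $\Omega$ and $V$. This fixes $u_{\mathrm c}$ and $\hat a^t$. By Lemma 2, $z$ is uniform on a sphere in an affine subspace of codimension at most $t$. Whenever $\mathcal T_a$ is possible, the squared radius is
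$$
\|u_{\mathrm c}\|^2v_{\mathrm z}(\hat a^t)=M\{v_{\mathrm z}(a)+O(\xi)\}.
$$
By (T1) and Lemma 5, integrating the factor $p=\mathrm z$ over $U$, on $\mathcal T_a$, gives at most $v_{\mathrm z}(a)^{-M/2}e^{C\xi N}$. Integrating the factor $p=\mathrm b$ over $V$ in the same way yields
$$
\mathbb P(B\cap\mathcal T_a)\le e^{C(\tau+\xi)N}\Lambda(a)\,\mathbb Q(B\cap\mathcal S_a). \tag{15}
$$

*Lower bound for $\mathbb Q_a$.* Under $\mathbb Q$, the $g_j$ are standard Gaussian. By (13), step $j$ contributes to $\log(d\mathbb Q_a/d\mathbb Q)$ the amount
$$
\frac n2\log\frac{v_-}{v_+}
+\frac1{2v_+}\left\{2a_j\langle g_j,\varrho_j\rangle-a_j^2\|g_j\|^2-\frac{a_j^2}{v_-}\|\varrho_j\|^2\right\}, \tag{16}
$$
where $n=n_q$. The logarithmic terms telescope to $\log\Lambda(a)$.

On $\mathcal S_a$, we have $\|g_j\|^2/n=1+O(\xi)$ and $\|\varrho_j\|^2/n=v_-+O(\xi)$, uniformly in $j$. Fix $q$, and write $\tilde a_l=\langle e_l^q,\tilde u_q\rangle/\sqrt n$. By (11),
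$$
\frac{\langle g_j,\varrho_j\rangle}{n}
=\frac{\chi_j}{\sqrt n}\tilde a_j+\sum_{l<j,\ l\sim q}\frac{\zeta_{jl}}{\sqrt n}(\tilde a_l-a_l)
=:a_j+d_j.
$$
The definition of $\mathcal S_a$ gives $\sum_{j:p_j'=q}d_j^2\le C\xi^2$.

The braces in (16) thus equal $n\{2a_jd_j+O(\xi)a_j^2\}$. Since $\|a\|^2\le2$, the Cauchy–Schwarz inequality bounds their total contribution by $C\xi N$, whatever the number of steps. Hence $d\mathbb Q_a/d\mathbb Q\ge\Lambda(a)e^{-C\xi N}$ on $\mathcal S_a$. Combining this with (15) proves (14). ∎

### C. Union Bound over the Overlaps

On $\mathcal K_t$, the map $\Gamma$ takes values in $[0,1/v_0]^4$. It is also Lipschitz, with a constant independent of $t$. Indeed, its summands are $a_j^2/\{v_p(a^j)v_p(a^{j-1})\}$, each $v_p(a^j)$ is 2-Lipschitz in $a$, and $\|a\|^2\le2$.

Take $\beta$ from Lemma 3 with $L=1/v_0$ and tolerance $\epsilon/2$. It does not depend on $\tau$ or $\xi$. Choose these parameters so that the factor in (14) is at most $e^{\beta N/2}$. For each $t\le\kappa N$, fix a $\xi$-net of $\mathcal K_t\times[-1,1]$ with at most $(5/\xi)^{t+1}$ points.

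Suppose that $\mathcal T$ holds, $\hat a^t\in\mathcal K_t$, and (10) fails. Let $(a,a_{t+1})$ be a net point within $\xi$ of $\hat a^{t+1}$. With $p=p_{t+1}$, define
$$
\hat u=\sqrt{n_p}\sum_{j\le t+1,\ j\sim p}a_je_j^p.
$$
For a fixed net point, this is a function of $(s,y,g_1,\dots,g_t)$, because $e_{t+1}^p$ is a query. By (12) and uniform continuity of $m_p$, for small $\xi$,
$$
\frac{\|\tilde u_p-\hat u\|^2}{n_p}\le v_p(\hat a^{t+1})+C\xi\le m_p(\Gamma(a))-\frac\epsilon2.
$$
Let $B$ be the event that the left side is at most the right side. Lemma 3 gives $\mathbb Q_a(B)\le e^{-\beta N}$, so Lemma 7 gives $\mathbb P(B\cap\mathcal T_a)\le e^{-\beta N/2}$.

The probability of any failure is consequently at most
$$
\mathbb P(\mathcal T^{\mathrm c})+(\kappa N+1)(5/\xi)^{\kappa N+1}e^{-\beta N/2}.
$$
This tends to zero for small $\kappa$, and Theorem 2 follows. ∎

## V. Proof of Theorem 1(a)

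Under regularity conditions on the posterior means, this part follows from known SE theorems [1], [6], [7]. We give a proof under Assumptions 1–3 alone. It uses the sufficient-statistic view of EP in [19], [20].

### A. An Approximate Trajectory

Take $\bar u_{\mathrm z}=\bar z$ from Lemma 4, and construct $\bar u_{\mathrm b}\approx u_{\mathrm b}$ in the same way. Couple each $\bar y_i$ maximally with $y_i$. By Lemma 4 with $F(r)=f(\cdot|r)$, they differ at a vanishing fraction of indices. We obtain a copy of the decoupled model with $\bar u_p\approx u_p$ at all ports.

For a fixed number of steps, we construct fresh standard Gaussian vectors $w_j$ such that
$$
\bar h_q^t=\sum_{j\le t,\ p_j'=q}\big(\Delta_j\bar u_q+\sqrt{\Delta_j}\,w_j\big),\qquad
\Delta_j=\gamma^j_{p_j'}-\gamma^{j-1}_{p_j'}, \tag{17}
$$
satisfies (5) up to $\approx$, with $\bar y$ in place of $y$. The sums in (17) are sufficient statistics for their summands.

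Call a vector at port $p$ *local* if its $i$th element is a function of the $i$th elements of the observations made so far in its group. We require a fixed square-integrable function at $\mathrm x,\mathrm z$, and a linear function with bounded deterministic coefficients at $\mathrm b,\mathrm c$. The posterior mean $\eta_p$ is local. For every local $\ell$, the law of large numbers gives
$$
\langle u_p-\eta_p,\ell\rangle/n_p\to0,\qquad\|u_p-\eta_p\|^2/n_p\to m_p(\gamma). \tag{18}
$$

Let $\mu_p$ be the projection of $u_p$ on the recorded span, and put $v_p=(1+\gamma_p+\gamma_{p'})^{-1}$. We maintain three properties, all true initially:

1. $\|u_p-\mu_p\|^2/n_p\to v_p$.
2. $\mu_p/v_p\approx\bar h_p+O_{p'}\bar h_{p'}$.
3. The vector $\mu_p$, and each recorded vector multiplied by $\sqrt{n_p}$, is local up to $\approx$.

Consider step $j$ at port $p$. Write $n=n_p$, $v_-=v_p$, $v_+=m_p(\gamma)$, and $a=\sqrt{v_--v_+}$. By (6), $\Delta_j=1/v_+-1/v_-$. Let $d$ be the component of $\eta_p$ orthogonal to the recorded span. By (18),
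$$
d\approx\eta_p-\mu_p,\qquad\|d\|^2/n\to a^2,\qquad\langle d,u_p\rangle/n\to a^2.
$$
If $a=0$, no query is needed, and property 2 already gives (5).

Otherwise, record $e=d/\|d\|$ and $O_pe$. Decompose $e$ along $u_p-\mu_p$ and its orthogonal complement. Apply Lemma 2 to the second component, treating $V^{\mathrm T}x$ and $Uu_{\mathrm c}$ as two preliminary queries. It gives a fresh standard Gaussian $w_j$ with
$$
\sqrt n\,O_pe\approx\frac a{v_-}(u_{p'}-\mu_{p'})+\sqrt{\frac{v_+}{v_-}}\,w_j.
$$
The new projections satisfy $\mu_p^+\approx\eta_p$ and $\mu_{p'}^+\approx\mu_{p'}+a\sqrt n\,O_pe$. Therefore
$$
\frac{\mu_{p'}^+}{v_+}-\frac{\mu_{p'}}{v_-}\approx\Delta_j\bar u_{p'}+\sqrt{\Delta_j}\,w_j.
$$
All three properties persist. Property 2 and $\mu_p^+\approx\eta_p$ give (5).

### B. Implementation with Products by $A$ and $A^{\mathrm T}$

Store $h_{\mathrm x}$, $Vh_{\mathrm b}$, $Uh_{\mathrm c}$, and $h_{\mathrm z}$. In these variables, (5) requires only element-wise posterior means and
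$$
V\eta_{\mathrm b}=\{(1+\gamma_{\mathrm b})I+\gamma_{\mathrm c}A^{\mathrm T}A\}^{-1}(Vh_{\mathrm b}+A^{\mathrm T}Uh_{\mathrm c}),\qquad U\eta_{\mathrm c}=AV\eta_{\mathrm b}.
$$
Approximate each inverse by a polynomial, uniformly on $[0,\lambda_{\max}]$. Approximate each scalar posterior mean in $L^2$ by a bounded Lipschitz function. Boundedness makes the indices with $y_i\ne\bar y_i$ negligible.

Fix $t$ with $m_{\mathrm x}(\gamma^t)\le\mathcal E(0)+\epsilon/2$, and output the approximation of $\eta_{\mathrm x}$ after step $t$. Choose the approximations from the last step backwards, so that each error is small relative to the later Lipschitz constants. W.h.p., the output is then within an arbitrarily small multiple of $\sqrt N$ of the posterior mean based on (17). The number of products is independent of $N$. ∎

## VI. Spiked Wigner Matrices

The comparison argument also applies to low-rank estimation. Let $(x,s)$ satisfy Assumption 1, and let
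$$
Y=\frac{\sqrt\lambda}{N}xx^{\mathrm T}+\frac{G+G^{\mathrm T}}{\sqrt{2N}},
$$
where $G$ is an independent matrix with i.i.d. standard Gaussian elements. The SE of Bayes-optimal AMP is $q\leftarrow1-m_{\mathrm x}(\lambda q)$ [12].

**Theorem 3.** Suppose that $\bar q\in(0,1)$ satisfies $1-m_{\mathrm x}(\lambda\bar q)<\bar q$. There is $\kappa>0$ such that every sequence of algorithms using $s$ and at most $\kappa N$ products with $Y$ satisfies $\langle\hat x,x\rangle^2\le\bar qN\|\hat x\|^2$ w.h.p.

*Proof.* Take orthonormal queries $e_j$, and append one so that their span contains $\hat x$. Put $\hat a_j=\langle e_j,x\rangle/\sqrt N$, and let $\Pi_j$ project onto the complement of $e_1,\dots,e_j$.

Define $g_j$ as $\sqrt N(\Pi_j+2^{-1/2}e_je_j^{\mathrm T})Ye_j$ plus an independent standard Gaussian vector in the span of the earlier queries. Since $Y$ is symmetric, $g_j$ and the past determine $Ye_j$. The noise restricted to the complement of the earlier queries is independent of the past, as observed in [17]. Given $x$ and the past, therefore, $g_j\sim\mathcal N(\theta_j(\hat a),I)$, where
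$$
\theta_j(a)=\sqrt\lambda\,a_j\Big\{x-\sqrt N\sum_{l<j}a_le_l-\sqrt N(1-2^{-1/2})a_je_j\Big\}.
$$

For deterministic $a\in\mathbb R^t$ with $\|a\|\le2$, let $\mathbb Q_a$ use the means $\theta_j(a)$. After known terms are removed, the history consists of AWGN observations of $x$ with total SNR $\lambda\|a\|^2$.

On $\mathcal T_a=\{\|x\|^2\le2N,\ \|\hat a^t-a\|\le\xi\}$, we have
$$
D:=\sum_{j\le t}\|\theta_j(\hat a)-\theta_j(a)\|^2\le C\xi^2N.
$$
The differences of means are predictable, so $(d\mathbb P/d\mathbb Q_a)^2e^{-D}$ has expectation one under $\mathbb Q_a$. The Cauchy–Schwarz inequality gives
$$
\mathbb P(B\cap\mathcal T_a)\le e^{C\xi^2N}\mathbb Q_a(B)^{1/2}.
$$

Apply Lemma 3 to the estimator $\sqrt N\sum_{j\le t+1}a_je_j$, and take a union bound over a net of the ball of radius two, as in Section IV-C. For any $\epsilon>0$ and small $\kappa$, w.h.p.,
$$
\|\hat a^{t+1}\|^2\le1-m_{\mathrm x}(\lambda\|\hat a^t\|^2)+\epsilon\qquad\text{for all }t\le\kappa N.
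$$
Choose $\epsilon<\bar q-1+m_{\mathrm x}(\lambda\bar q)$. Induction gives $\|\hat a^{t+1}\|^2\le\bar q$ throughout, which proves the theorem. ∎
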